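\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Tor}{\mathsf{Tor}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\depth}{depth}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
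\newcommand{\wt}{\widetilde}

\begin{document}
\title[Fourier-Mukai transforms on singular threefolds]
{Fourier-Mukai transforms and stable sheaves on singular minimal threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Bridgeland--Maciocia criterion for Fourier-Mukai transforms to
varieties with isolated hypersurface singularities. It holds with the original
dimension bound in every even dimension and for $\QQ$-factorial threefolds.
We deduce that two minimal threefolds of positive Kodaira dimension, with
arbitrary $\QQ$-factorial terminal singularities, have derived equivalent
canonical stacks if and only if the generic fibres of their Iitaka fibrations
are derived equivalent. We also show that derived equivalent smooth threefolds
of non-negative Kodaira dimension have derived equivalent minimal models.
\end{abstract}

\maketitle

\section{Introduction}
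\label{sec:intro}

Since the work of Mukai \cite{MukaiK3}, moduli spaces of sheaves have been the
main source of equivalences between derived categories. The standard tool is a
theorem of Bridgeland and Maciocia \cite{BM}, which is closely related to the
theorem of Bridgeland, King and Reid \cite{BKR}. Let $X$ be smooth and
projective of dimension $n$. Let $Y$ be a projective $n$-dimensional fine moduli
space of stable sheaves $\cP_{y}$ on $X$ with
$\cP_{y}\otimes\omega_{X}\cong\cP_{y}$. The theorem says that the universal
sheaf induces an equivalence $D^{b}(Y)\rightarrow D^{b}(X)$ as soon as
\begin{equation}\label{bound}
  \dim\{(y,y')\in Y\times Y \mid \Ext^{\ast}(\cP_{y},\cP_{y'})\ne 0\}\le n+1.
\end{equation}
Its proof rests on Serre duality and on the intersection theorem for bounded
complexes of vector bundles. Neither is available if $X$ is singular, because
$\Ext^{i}(\cP_{y},\cP_{y'})$ can then be non-zero for infinitely many $i$.

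Equivalences between singular varieties have been obtained by more special
methods. Burban and Kreu{\ss}ler \cite{BK} used twist functors to construct the
transform on singular Weierstra{\ss} cubics. Arinkin \cite{Arinkin} treated
compactified Jacobians, and Yoshioka \cite{YoshiokaPerverse} studied surfaces
with rational double points through their resolutions. Chen \cite{Chen} extended
Bridgeland's theorem on flops \cite{Bridgeland} to Gorenstein terminal
threefolds by smoothing a neighbourhood of the flopping curve. Kawamata
\cite{KawamataDK} and Abramovich and Chen \cite{AC} removed the Gorenstein
assumption. For full faithfulness on Gorenstein schemes, see \cite{HLS}.

In dimension three singularities cannot be avoided, because minimal models have
them. Fourier-Mukai partners of surfaces are described in \cite{BMsurfaces} and
\cite{KawamataDK}. The latter paper also deals with threefolds of general type,
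and Toda \cite{Toda} determined the partners of smooth threefolds of Kodaira
dimension two. A threefold with quotient singularities can be replaced by a
smooth stack, but for a general terminal threefold $X$ the canonical stack $\cX$
is still singular. The need for techniques which handle such points was recently
pointed out by Chen and N\'u\~nez \cite{ChenNunez}.

In this paper we prove a singular version of the Bridgeland--Maciocia theorem and
use it to describe the Fourier-Mukai partners of all minimal threefolds of
positive Kodaira dimension. The content of the sections is as follows.

In section \ref{sec:serre} we measure the failure of Serre duality for two
families of sheaves by a form of Buchweitz's Tate cohomology \cite{Buchweitz}.
For isolated hypersurface singularities it has period two. A depth estimate
shows that condition (\ref{bound}) forces every second Tate group to vanish.

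The first main result (theorem \ref{criterion}) is proved in section
\ref{sec:fm}. If $X$ has isolated hypersurface singularities and (\ref{bound})
holds, then
$$
  \left\{\begin{array}{c}
    n\text{ is even, or}\\ X\text{ is a $\QQ$-factorial threefold}
  \end{array}\right\}
  \quad\Longrightarrow\quad D^{b}(Y)\cong D^{b}(X),
$$
and $Y$ has the same singularities as $X$. In every odd dimension $n\ge3$ we
identify the only possible obstruction. For threefolds it is detected by
Hochster's theta invariant. The relation between this invariant, factoriality
and rigid modules is due to Dao \cite{Dao}; see also Dao and Kurano \cite{DK} and
Iyama and Wemyss \cite{IW}. No resolution and no smoothing of $X$ is used.

In sections \ref{sec:generic} and \ref{sec:stable} we consider a terminal
threefold which is fibred in curves or surfaces with numerically trivial
canonical class. We extend each Fourier-Mukai partner of the generic fibre to a
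projective moduli space of stable sheaves on the fibres. Nothing is assumed
about the degenerate fibres.

The second main result (theorem \ref{main}) is proved in section
\ref{sec:minimal}. For two such fibrations $X\rightarrow S$ and
$X'\rightarrow S$, with generic fibres $F$ and $F'$, it says
$$
  D^{b}(F)\cong D^{b}(F')\text{ over }\CC(S)
  \quad\Longrightarrow\quad D^{b}(\cX)\cong D^{b}(\cX').
$$
It follows that the partners of a minimal threefold of positive Kodaira
dimension are exactly the minimal models of the partners of the generic fibre
of its Iitaka fibration (corollary \ref{classification}). It also follows that
the derived category of a smooth threefold of non-negative Kodaira dimension
determines that of its minimal models (corollary \ref{mmp}). If $F$ is a K3 or
an Enriques surface, we do not claim that the \emph{given} equivalence of
generic fibres extends, as the proof replaces it by another one.

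We work over $\CC$. Tensor products of complexes are derived, and
$E^{\vee}=\R\mathcal{H}om(E,\cO)$. \emph{Derived equivalent} means that some
integral functor is an equivalence between the bounded derived categories of
coherent sheaves. A \emph{minimal threefold} is projective, $\QQ$-factorial and
terminal, with nef canonical class. We use the minimal model programme for
threefolds \cite{KM} and log abundance \cite{KMM} freely.

\section{Serre duality and hypersurface singularities}
\label{sec:serre}

Let $R$ be the local ring of an isolated hypersurface singularity. Hochster's
invariant of two objects $M,N\in D^{b}(R)$ is
$$\theta(M,N)=\ell(\Tor_{2i}^{R}(M,N))-\ell(\Tor_{2i+1}^{R}(M,N)),\qquad i\gg0.$$
We shall use three known results.

\begin{theorem}\label{known}
  \begin{itemize}
  \item[(i)] \textup{(\cite{HW}, \cite{AB})} If $\Ext^{i}_{R}(M,N)=0$ for
    $i\gg0$, then $M$ or $N$ is perfect.
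  \item[(ii)] \textup{(\cite{DK}, Thm.~1.2 and Lemma 7.7)} If $\dim R=3$, then
    $\theta(M,N)$ depends only on the classes of $\det M$ and $\det N$, and so
    defines a bilinear form on $\Cl(R)$. Moreover, $\theta(L,L)>0$ for each
    reflexive module $L$ of rank one which is not free.
  \item[(iii)] \textup{(\cite{HK})} The completion $\widehat{R}$ is determined
    by its dimension and its dg singularity category.
  \end{itemize}
\end{theorem}

In this section and the next, $X$ is an integral quasi-projective variety of
dimension $n\ge2$ with isolated hypersurface singularities. In particular, it is
normal and Gorenstein.

Let $W$ be a variety. Let $\cP_{1},\cP_{2}$ be coherent sheaves on $W\times X$
which are flat over $W$ and whose supports are proper over $W$. If $p$ is the
projection to $W$, we define
$$
  Q=\R p_{\ast}(\cP_{1}\otimes\cP_{2}^{\vee}\otimes\omega_{X})[n]
  \quad\text{ and }\quad
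  Q'=\R p_{\ast}(\cP_{1}^{\vee}\otimes\cP_{2}).
$$
These complexes are bounded above and have coherent cohomology. We use the same
letters after localisation on $W$.

\begin{lemma}\label{tate}
  Let $A=\cO_{W,w}$, where $w$ need not be closed. Let $M$ be a bounded complex
  of arbitrary $A$-modules. Then
  \begin{equation}\label{duality}
    \Ext^{i}_{A}(Q,M)\cong\Ext^{i}(\cP_{1},\cP_{2}\otimes_{A}M),
  \end{equation}
  and there is a long exact sequence
  \begin{equation}\label{les}
    H^{i}(Q'\otimes M)\rightarrow\Ext^{i}_{A}(Q,M)\rightarrow\T^{i}(M)
    \rightarrow H^{i+1}(Q'\otimes M)
  \end{equation}
  in which $\T^{i}(M)\cong\T^{i+2}(M)$ for all $i\in\ZZ$. If, for each singular
  point $x\in X$, one of $\cP_{1},\cP_{2}$ is perfect at $(w,x)$, then
  $\T^{\ast}(M)=0$.
\end{lemma}

\begin{proof}
  Locally, the $n$-th syzygy of $\cP_{j}$ is flat over $A$ with maximal
  Cohen--Macaulay fibres. As $X$ is Gorenstein, it follows that
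  $\cP_{j}^{\vee}$ is bounded and of finite Tor-dimension over $A$, and that
  $$\R\mathcal{H}om(\cP_{j},\cO\otimes M)\cong\cP_{j}^{\vee}\otimes M,\qquad
    \R\mathcal{H}om(\cP_{j}^{\vee},\cO\otimes M)\cong\cP_{j}\otimes M.$$
  The second formula and Grothendieck duality give (\ref{duality}).

  We define $\T^{\ast}(M)$ to be the hypercohomology of the cone of the natural
  map
  $$\nu:\cP_{1}^{\vee}\otimes\cP_{2}\otimes M\longrightarrow
    \R\mathcal{H}om(\cP_{1},\cP_{2}\otimes M).$$
  This gives (\ref{les}). The map $\nu$ is an isomorphism wherever $\cP_{1}$ is
  perfect and, by the first formula, wherever $\cP_{2}$ is perfect. This proves
  the last statement. It also shows that the cone is supported on the disjoint
  affine schemes $\Spec A\times\{x\}$ with $x$ singular.

  To prove periodicity we may therefore replace $X$ by an affine neighbourhood
  of $x$ with an embedding $i$ as a principal divisor in a smooth variety. There
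  is a distinguished triangle
  $$\boldsymbol{L}i^{\ast}i_{\ast}\cP_{1}\longrightarrow\cP_{1}
    \longrightarrow\cP_{1}[2].$$
  Its first term is perfect, because $i_{\ast}\cP_{1}$ is an $A$-flat sheaf on a
  smooth $A$-scheme. The cone of $\nu$ is an exact functor of $\cP_{1}$ which
  vanishes on perfect complexes. Hence it is isomorphic to its shift by two.
\end{proof}

\begin{remark}\label{degrees}
  Let $E_{1},E_{2}$ be the fibres of $\cP_{1},\cP_{2}$ over a closed point $w$.
  By (\ref{duality}),
  \begin{align*}
    H^{-i}(Q\otimes\CC(w))^{\ast}&\cong\Ext^{i}(E_{1},E_{2}),\\
    H^{n-i}(Q'\otimes\CC(w))^{\ast}&\cong\Ext^{i}(E_{2},E_{1}\otimes\omega_{X}).
  \end{align*}
  Nakayama's lemma gives $Q\in D^{\le0}$ and $Q'\in D^{\le n}$. If both groups on
  the right vanish for $i=0$, then $Q\in D^{\le-1}$ and $Q'\in D^{\le n-1}$ near
  $w$. By (\ref{les}), the groups $\Ext^{i}(E_{1},E_{2})$ have period two for
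  $i>n$. Therefore the support of $Q$ is the union of the supports of
  $H^{0}(Q),\ldots,H^{-n-2}(Q)$. In particular, it is closed.
\end{remark}

\begin{remark}\label{herbrand}
  The same argument applies to the map $M^{\vee}\otimes N\rightarrow\R\Hom(M,N)$
  for $M,N\in D^{b}(R)$. If $\dim R=3$ and $i\gg0$, periodicity of its cone and
  theorem \ref{known} (ii) give
  $$\ell(\Ext^{2i}_{R}(M,N))-\ell(\Ext^{2i+1}_{R}(M,N))
    =-\theta(M^{\vee},N)=\theta(M,N).$$
\end{remark}

Let $k$ be the residue field of $A$. The depth of a bounded complex $M$ is the
smallest $i$ with $\Ext^{i}_{A}(k,M)\ne0$. Suppose it is finite. If
$N\in D^{-}(A)$ has cohomology of finite length and its highest non-zero
cohomology lies in degree $a$, induction on the length and truncation show that
\begin{equation}\label{depth}
  \min\{i\mid\Ext^{i}_{A}(N,M)\ne0\}=\depth M-a.
\end{equation}
By a theorem of Hochster \cite{Hochster}, $A$ has a big Cohen--Macaulay module.
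Such a module need not be finitely generated, and its depth is $\dim A$. As in
Hochster's proof of the intersection theorem and in \cite{BI}, we test complexes
against these modules.

\begin{proposition}\label{gap}
  Suppose $\dim A\ge n-1$, $Q\in D^{\le-1}(A)$ and $Q'\in D^{\le n-1}(A)$. Suppose
  also that $Q$ is non-zero and has cohomology of finite length. Then
  $\dim A=n-1$, and each $A$-module $M$ of depth $\dim A$ satisfies
  $$\T^{n-1}(M)=0\quad\text{ and }\quad\T^{n}(M)\ne0.$$
\end{proposition}

\begin{proof}
  Put $c=\dim A$. By (\ref{depth}), $\Ext^{i}_{A}(Q,M)$ vanishes for $i\le c$ and
  is non-zero for some $i\ge c+1\ge n$. By (\ref{les}), this group is isomorphic
  to $\T^{i}(M)$ for $i\ge n$ and surjects onto it for $i=n-1$. So
  $\T^{n-1}(M)=0$, but not all $\T^{i}(M)$ vanish. Periodicity gives
  $\Ext^{n}_{A}(Q,M)\cong\T^{n}(M)\ne0$, hence $c<n$.
\end{proof}

\section{Fourier-Mukai functors on singular varieties}
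\label{sec:fm}

Let $Y$ be an integral variety of dimension $n$, and suppose that $X$ and $Y$
are projective over an affine variety $S$, which may be a point. Let $\cP$ be a
coherent sheaf on $Y\times_{S}X$ which is flat over $Y$. We regard it as a sheaf
on $Y\times X$, with projections $p$ and $q$ to $Y$ and $X$. We allow $\cP$ to be
twisted by the inverse of a Brauer class $\alpha$ on $Y$. Local arguments are
then carried out on an \'etale cover of $Y$. The functor of interest is
$$\Phi:D^{b}(Y,\alpha)\rightarrow D^{b}(X),\qquad
  \Phi(F)=\R q_{\ast}(\cP\otimes p^{\ast}F).$$
We make the following assumptions, in which $y,y'$ are closed points.
\begin{itemize}
\item[(A)] $\cP_{y}\otimes\omega_{X}\cong\cP_{y}$.
\item[(B)] $\Hom(\cP_{y},\cP_{y'})$ is $\CC$ if $y=y'$ and zero otherwise.
\item[(C)] The Kodaira--Spencer maps $T_{y}Y\rightarrow\Ext^{1}(\cP_{y},\cP_{y})$
  are injective.
\item[(D)] The set $\Sigma=\{(y,y')\mid\Ext^{\ast}(\cP_{y},\cP_{y'})\ne0\}$ has
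  dimension at most $n+1$.
\end{itemize}
Condition (D) holds, for example, if $\dim Y\times_{S}Y\le n+1$. For a singular
point $x\in X$, let $Z_{x}\subset Y$ be the closed set of those $y$ for which
$\cP_{y}$ is not perfect at $x$.

\begin{theorem}\label{criterion}
  Assume \textup{(A)--(D)}. The functor $\Phi$ is an equivalence if and only if
  none of the sets $Z_{x}$ has dimension $(n+1)/2$. It is an equivalence in both
  of the following cases:
  \begin{itemize}
  \item[(i)] $n$ is even;
  \item[(ii)] $n=3$, and a finite group $G$, possibly trivial, acts on $X$ and
    $Y$ in such a way that $g_{\ast}\cP_{y}\cong\cP_{gy}$ and $X/G$ is
    $\QQ$-factorial.
  \end{itemize}
  If $\Phi$ is an equivalence, it identifies the subcategories of perfect
  complexes, and there is a bijection between the singular points of $X$ and of
  $Y$ which preserves the completed local rings.
\end{theorem}

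The proof is divided into four propositions. We apply section \ref{sec:serre}
to $W=Y\times Y$ and the two pull-backs of $\cP$. The support of $Q$ is
$\Sigma$, which contains the diagonal $\Delta$. By remark \ref{degrees}, outside
$\Delta$ we have $Q\in D^{\le-1}$ and $Q'\in D^{\le n-1}$.

In high degrees, the $\Ext$ groups of two bounded complexes on $X$ are the sums
of the local $\Ext$ groups at the singular points. Theorem \ref{known} (i)
therefore gives
\begin{equation}\label{square}
  Z_{x}\times Z_{x}\subset\Sigma,\qquad\text{hence}\qquad
  \dim Z_{x}\le(n+1)/2.
\end{equation}

\begin{proposition}\label{purity}
  Each irreducible component of $\Sigma$ other than $\Delta$ is a product of two
  components of some $Z_{x}$, both of dimension $(n+1)/2$.
\end{proposition}

\begin{proof}
  Let $w$ be the generic point of such a component. By (D), proposition
  \ref{gap} applies to $\cO_{Y\times Y,w}$. So the component has dimension $n+1$,
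  and $\T^{\ast}(M)\ne0$ for some $M$. By the last statement of lemma \ref{tate},
  $w$ lies in some $Z_{x}\times Z_{x}$. The claim now follows from (\ref{square}).
\end{proof}

\begin{proposition}\label{threefold}
  In case \textup{(ii)} of theorem \ref{criterion}, we have $\Sigma=\Delta$.
\end{proposition}

\begin{proof}
  Suppose not. Then some $Z_{x}$ contains a surface $Z$. Let $Z'$ be the union
  of all the sets $Z_{x}$. It is $G$-invariant and of dimension two. Choose an
  integral closed curve $C\subset Y$ which meets $Z$ and is not contained in
  $Z'$. Then choose a second curve with these properties which is disjoint from
  $GC$. General complete intersections through suitable points of $Z$ will do.

  Let $C_{1}$ be the product of $G$ and the normalisation of $C$, and let
  $C_{2}$ be the normalisation of the second curve. By Tsen's theorem $\alpha$ is
  trivial on smooth curves. We therefore have untwisted families $\cP_{1}$ on
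  $C_{1}\times X$ and $\cP_{2}$ on $C_{2}\times X$. Here $\cP_{2}$ is the
  pull-back of $\cP$, and on the component of $C_{1}$ indexed by $g$ we take the
  pull-back of $\cP$ translated by $g$ on $X$.

  Now form $Q$ and $Q'$ on the smooth surface $W=C_{1}\times C_{2}$. Its image in
  $Y\times Y$ misses $\Delta$. By proposition \ref{purity} and (\ref{square}),
  the support of $Q$ is the preimage of $\bigcup_{x}Z_{x}\times Z_{x}$, which is
  finite and non-empty. At each of its points, proposition \ref{gap} with $M=A$
  shows that $\T^{i}(A)$ vanishes precisely for even $i$. At all other points
  $\T^{\ast}(A)=0$. For $j<0$, (\ref{les}) identifies the stalks of $H^{j}(Q')$
  with $\T^{j-1}(A)$. Hence
  \begin{equation}\label{parity}
    H^{j}(Q')\ne0\text{ for even }j<0,\qquad H^{j}(Q')=0\text{ for odd }j<0.
  \end{equation}

  Outside a finite subset of $W\times X$, one of the factors of
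  $\cP_{1}^{\vee}\otimes\cP_{2}$ is perfect. So the cohomology sheaves of this
  complex have finite support in degrees $j\ll0$, and their lengths can be
  computed after taking the direct image to $W$ or to $X$. The first direct
  image is $Q'$. By the K\"unneth formula the second is $N_{1}\otimes N_{2}$,
  where $N_{1},N_{2}\in D^{b}(X)$ are the direct images of $\cP_{1}^{\vee}$ and
  $\cP_{2}$ from $C_{1}\times X$ and $C_{2}\times X$. Thus (\ref{parity}) gives
  $$\sum_{x}\theta((N_{1})_{x},(N_{2})_{x})>0.$$
  On the other hand, $\det N_{1}$ is the class of a divisor of the form
  $\sum_{g\in G}gD$. This divisor is pulled back from $X/G$, so it is
  $\QQ$-Cartier. By theorem \ref{known} (ii), every term in the sum is zero. This
  is a contradiction.
\end{proof}

The functor $\Phi$ extends to the unbounded derived categories of quasi-coherent
sheaves. There it has a left adjoint $\Psi$ and a right adjoint $\Phi^{!}$, which
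are given on bounded complexes by
$$\Psi(E)=\R p_{\ast}(\cP^{\vee}\otimes q^{\ast}(E\otimes\omega_{X}))[n],\qquad
  \Phi^{!}(E)=\R p_{\ast}\R\mathcal{H}om(\cP,q^{!}E);$$
see \cite{Rizzardo}. The functor $\Psi$ preserves perfect complexes. If
$E\in D^{b}(X)$, both complexes have coherent cohomology. The first is bounded
above and the second is bounded below. The kernel of $\Psi\Phi$ is the complex
$Q$ on $Y\times Y$, and the counit is induced by a morphism
$Q\rightarrow\cO_{\Delta}$.

\begin{proposition}\label{faithful}
  If $\Sigma=\Delta$, the morphism $Q\rightarrow\cO_{\Delta}$ is an isomorphism.
\end{proposition}

\begin{proof}
  We first consider $H^{0}(Q)$, following \cite{BM}. Its restriction to
  $\{y\}\times Y$ is $H^{0}(\Psi\cP_{y})$. By (B), this is the structure sheaf of
  a finite subscheme supported at $y$. If its length were at least two, it would
  surject onto $\cO_{t}$ for a subscheme $t$ of length two. By adjunction, the
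  map $\Phi(\cO_{t})\rightarrow\cP_{y}$ would split, contrary to (C). So
  $H^{0}(Q)$ is locally generated by one element over the first factor $Y$. As it
  surjects onto $\cO_{\Delta}$, we have $H^{0}(Q)\cong\cO_{\Delta}$.

  Suppose that $N=\tau_{\le-1}Q$ is not zero. Choose a point $w\in\Delta$ in the
  support of $N$ which has no proper generisation in this support. Over
  $A=\cO_{Y\times Y,w}$, the cohomology of $N$ has finite length. Let $y\in Y$ be
  the corresponding point, $R=\cO_{Y,y}$ and $c=\dim R$. Let $B$ be a big
  Cohen--Macaulay $R$-module. Let $\omega_{Y}^{\bullet}$ be the dualising
  complex, placed in degree $-n$ on the smooth locus. We define $M$ to be the
  stalk at $w$ of
  $$\omega_{Y}^{\bullet}\boxtimes B\cong\mathrm{pr}_{2}^{!}B.$$
  Because the diagonal is a section of $\mathrm{pr}_{2}$, we have
  $\R\Hom_{A}(R,M)\cong B$. This has two consequences. First, $\depth M=c$.
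  Second, $\Ext^{i}_{A}(Q,M)\cong\Ext^{i}_{A}(N,M)$ for $i\ge1$. By
  (\ref{depth}),
  \begin{equation}\label{window}
    \begin{aligned}
      \Ext^{i}_{A}(Q,M)&=0&&\text{for }1\le i\le c,\\
      \Ext^{i}_{A}(Q,M)&\ne0&&\text{for some }i>c.
    \end{aligned}
  \end{equation}
  By local duality, the stalk of $\omega_{Y}^{\bullet}$ at $y$ lies in degrees at
  most $c-n-\depth R$. As $Q'\in D^{\le n}$, we obtain
  \begin{equation}\label{top}
    Q'\otimes M\in D^{\le c-\depth R}.
  \end{equation}
  Now (\ref{les}), (\ref{window}) and (\ref{top}) show $\T^{\ast}(M)\ne0$. So $y$
  lies in some $Z_{x}$. By (\ref{square}) this set is a single point, hence $c=n$.
  Since $R$ is a domain, $\depth R\ge1$. As $n\ge2$, the same three formulas give
  $\T^{n-1}(M)=\T^{n}(M)=0$. By periodicity $\T^{\ast}(M)=0$, which is a
  contradiction.
\end{proof}

\begin{proposition}\label{surjective}
  If $\Sigma=\Delta$, then $\Phi$ is an equivalence and identifies the
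  subcategories of perfect complexes.
\end{proposition}

\begin{proof}
  By proposition \ref{faithful}, $\Phi$ is fully faithful on the unbounded
  derived category. Let $E$ be a line bundle on $X$ and consider the triangle
  $$N\longrightarrow E\longrightarrow\Phi\Psi E\longrightarrow N[1].$$
  We have $N\in D^{b}(X)$ and $\Psi N=0$, so $\Ext^{\ast}(N,\cP_{y})=0$ for all
  $y$. By theorem \ref{known} (i), at each point of $X$ one of $N$ and $\cP_{y}$
  is perfect. Hence
  $\cP_{y}^{\vee}\otimes N\cong\R\mathcal{H}om(\cP_{y},N)$, and Serre duality
  holds for this pair. With (A) we get
  $$\Ext^{\ast}(\cO_{y},\Phi^{!}N)\cong\Ext^{\ast}(\cP_{y},N)=0.$$
  As $\Phi^{!}N$ is bounded below with coherent cohomology, it is zero. Therefore
  the triangle splits.

  Since $E$ is indecomposable, $N=0$ or $\Psi E=0$. The second case cannot occur
  if $E$ is a sufficiently negative power of an ample line bundle, because then
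  $\Hom(E,\cP_{y})\ne0$. These line bundles generate the unbounded derived
  category, and $\Phi\Psi$ commutes with direct sums. Hence $\Phi$ is an
  equivalence of the unbounded categories. It identifies their compact objects,
  which are the perfect complexes. Its inverse $\Psi\cong\Phi^{!}$ sends
  $D^{b}(X)$ to complexes which are bounded above and below.
\end{proof}

\begin{proof}[Proof of theorem \ref{criterion}]
  By proposition \ref{surjective}, $\Phi$ is an equivalence if and only if
  $\Sigma=\Delta$. By proposition \ref{purity} and (\ref{square}), this holds if
  and only if no $Z_{x}$ has dimension $(n+1)/2$. This condition is automatic in
  case (i), and case (ii) is proposition \ref{threefold}.

  Suppose $\Phi$ is an equivalence. The singular points of $Y$ are the finitely
  many $y$ for which $\cP_{y}$ is not perfect. The groups
  $\Ext^{i}(\cO_{y},\cO_{y})\cong\Ext^{i}(\cP_{y},\cP_{y})$ have bounded
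  dimension, so these points are hypersurface singularities (\cite{Avramov},
  section 8.1). Moreover, $\Phi$ induces an equivalence of the idempotent
  completed dg singularity categories. Each of them is the direct sum of the
  singularity categories of the completed local rings \cite{OrlovFormal}. By
  theorem \ref{known} (i) these summands have no orthogonal decomposition, so
  $\Phi$ matches them. Theorem \ref{known} (iii) finishes the proof.
\end{proof}

\begin{example}
  Let $X$ be a projective surface with isolated hypersurface singularities and
  $\omega_{X}\cong\cO_{X}$, for example any normal quartic in $\mathbb{P}^{3}$.
  Let $Y$ be a projective two-dimensional component of a moduli space of stable
  sheaves, with its reduced structure. Suppose its general member $E$ is perfect
  and $\chi(E,E)=0$. Then all $\Ext$ groups between two general members vanish,
  which is condition (D). So $D^{b}(Y,\alpha)\cong D^{b}(X)$. This extends Mukai's
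  theorem on K3 surfaces, and the singularities need not be rational.
\end{example}

\section{Canonical covers and generic fibres}
\label{sec:generic}

\begin{definition}
  A \emph{$K$-trivial fibration} is a surjective morphism $f:X\rightarrow S$ with
  connected fibres from a projective $\QQ$-factorial terminal threefold to a
  normal projective variety of positive dimension, such that
  $mK_{X}\sim f^{\ast}N$ for some $m>0$ and some Cartier divisor $N$.
\end{definition}

We do not assume that $f$ is flat. We write $K=\CC(S)$ and denote the generic
fibre by $F$. In this section and the next we suppose $\dim S\le2$. Then $F$ is
smooth. Over $\overline{K}$ it is an elliptic curve or a K3, Enriques, abelian
or bielliptic surface. Let $e$ be the order of $\omega_{F}$.

\subsection{Charts}
The \emph{canonical stack} $\cX$ is obtained by gluing the quotient stacks of the
local index one covers of $X$, see \cite{KawamataDK}, section 6. It coincides
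with $X$ if $X$ is Gorenstein. Put $G=\mu_{m}$ and fix an isomorphism
$\cO(mK_{X})\cong f^{\ast}\cO(N)$. A trivialisation of $\cO(N)$ on an affine open
subset $U\subset S$ defines a cyclic cover
$$\pi:\wt{X}=\Spec\bigoplus_{i=0}^{m-1}\cO(-iK_{X})\longrightarrow X_{U},
  \qquad[\wt{X}/G]\cong\cX_{U}.$$
We call $\wt{X}$ a \emph{chart}. It may be disconnected. The map $\pi$ is \'etale
outside a finite set, and $\wt{X}$ is terminal with trivial canonical sheaf.

Gorenstein terminal threefolds have isolated hypersurface singularities
(\cite{KM}, section 5.3), and their $\QQ$-Cartier Weil divisors are Cartier
(\cite{KawamataCrepant}, Lemma 5.1). In particular, each Weil divisor $D$ on $X$
defines a line bundle $\cO(D)$ on $\cX$.

To glue constructions on the charts, we use the gerbe $\cS\rightarrow S$ of
$m$-th roots of $\cO(N)$, with its tautological root $\mathcal{N}$. The line
bundle $\omega_{\cX}$ defines a morphism $\cX\rightarrow\cS$ under which
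$\mathcal{N}$ pulls back to $\omega_{\cX}$. The trivialisation above defines an
\'etale morphism $U\rightarrow\cS$, and $\wt{X}=\cX\times_{\cS}U$. Hence
constructions for $\wt{X}\rightarrow U$ which use only data from $\cX$ and commute
with \'etale base change descend to $\cS$.

\subsection{Equivalences of generic fibres}
Let $\wt{F}$ be the generic fibre of a chart over $U$. Its geometric components
are canonical covers of $F_{\overline{K}}$, of degree $e$, and $G$ permutes them
transitively. We fix a smooth projective variety $F'$ over $K$ which is derived
equivalent to $F$ over $K$.

\begin{proposition}\label{lift}
  There are a $G$-torsor $\wt{F}'\rightarrow F'$ and a $G$-equivariant
  Fourier-Mukai transform $\Theta:D^{b}(\wt{F}')\rightarrow D^{b}(\wt{F})$ over
  $K$ with the following properties.
  \begin{itemize}
  \item[(a)] If $\chi(\cO_{F})=0$, the kernel of $\Theta$ is a sheaf which is flat
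    over $\wt{F}'$. Its geometric fibres are simple semi-homogeneous vector
    bundles on translates of abelian subvarieties.
  \item[(b)] If $\chi(\cO_{F})\ne0$, the objects $\Theta(\cO_{y})$ have positive
    rank on the geometric component which supports them.
  \end{itemize}
\end{proposition}

\begin{proof}
  We lift the equivalence as in \cite{BMquotient}. Its kernel $\mathcal{E}$ comes
  with an isomorphism
  $\mathcal{E}\otimes\omega_{F'}\cong\mathcal{E}\otimes\omega_{F}$, which
  identifies the graded rings $\bigoplus_{i\in\ZZ}H^{0}(\omega^{i})$ of $F$ and
  $F'$ (\cite{Toda}, section 4). The trivialisation of $\omega_{F}^{m}$ which
  defines $\wt{F}$ thus gives one of $\omega_{F'}^{m}$. Let $\wt{F}'$ be the
  associated torsor. The equivalence now intertwines the $\ZZ/m$-graded monads
  given by tensoring with the algebras $\bigoplus_{i=0}^{m-1}\omega^{-i}$. These
  algebras are \'etale, so the categories of modules over the monads are
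  $D^{b}(\wt{F}')$ and $D^{b}(\wt{F})$ \cite{Balmer}. This gives an equivariant
  equivalence. Its kernel is $\mathcal{E}$, regarded as a complex on the \'etale
  cover $(\wt{F}'\times\wt{F})/G$ of $F'\times F$.

  If $\chi(\cO_{F})=0$, the geometric components are abelian varieties. Then (a)
  holds after a shift, by \cite{OrlovAbelian}, Prop.~3.2, and \cite{dJO}. By
  equivariance, the shift is the same on all components.

  Otherwise they are K3 surfaces. We may compose with shifts, with tensor
  products by line bundles from $F$, and with the twist functor along the
  structure sheaves of the components. All of these are equivariant and defined
  over $K$. Suppose the Mukai vector of $\Theta(\cO_{y})$ is $(0,c,s_{0})$. It is
  non-zero and $c^{2}=0$. By the Hodge index theorem, tensoring with a power of an
  ample line bundle achieves $s_{0}\ne0$. The twist functor then makes the rank
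  non-zero, and a shift makes it positive.
\end{proof}

Let $v$ be the numerical class of $\pi_{\ast}\Theta(\cO_{y})$ on
$F_{\overline{K}}$. It does not depend on the geometric point $y$, and its rank
$r$ is divisible by $e$. The equivariant complex $\Theta(\cO)^{\vee}$ descends to
a complex $\mathcal{W}$ on $F$, and
\begin{equation}\label{one}
  \chi(v\otimes\mathcal{W})=\chi(\Theta(\cO),\Theta(\cO_{y}))=1.
\end{equation}

\section{Semi-stable sheaves on degenerate fibres}
\label{sec:stable}

\begin{definition}
  Let $\lambda\in\QQ$. A coherent sheaf $E$ on a geometric fibre of a chart
  $\wt{X}\rightarrow U$ is \emph{of type $\lambda v$} if
  $\chi(E(D))=\lambda\chi(v(D))$ for all Weil divisors $D$ on $X$.
\end{definition}

We want to exclude strictly semi-stable sheaves of type $v$. If $X$ is smooth,
$\mathcal{W}$ extends to a perfect complex, and (\ref{one}) shows that the class
of $v$ is indivisible. In general no such extension is available. The next two
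results replace this argument.

\begin{lemma}\label{neron}
  Suppose $F$ is a surface with $\chi(\cO_{F})=0$. Let $Z$ be a Weil divisor on a
  chart such that $\pi_{\ast}Z$ is a rational multiple of a closed fibre $X_{s}$.
  Then each prime factor of the Cartier index of $\pi_{\ast}Z$ divides $e$.
\end{lemma}

\begin{proof}
  Let $p$ be a prime which does not divide $e$, and let $x\in\wt{X}$ lie over $s$.
  The divisor $\pi^{\ast}\pi_{\ast}Z=\sum_{g}gZ$ is Cartier. The index of
  $\pi_{\ast}Z$ at $\pi(x)$ is the order of the character by which the stabiliser
  of $x$ acts on the fibre of the associated line bundle. Let $H$ be the Sylow
  $p$-subgroup of this stabiliser and $V$ the component of $\wt{X}$ through $x$.
  It suffices to show that the pull-back $D$ of $\pi_{\ast}Z$ to $V_{1}=V/H$ is
  Cartier at the image of $x$.

  Let $V\rightarrow C$ be the Stein factorisation over $U$. The elements of $G$
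  which preserve $V$ and act trivially on $C$ form a group of order $e$. So $H$
  acts faithfully on $C$, and it fixes the image of $x$. We work \'etale locally
  around the corresponding point of $C/H$. The situation is then as follows.
  \begin{itemize}
  \item The generic fibre of $V_{1}\rightarrow C/H$ is a torsor under an abelian
    surface.
  \item $V$ is the normalised base change of $V_{1}$ along a totally ramified
    cover of degree $|H|$, and $V\rightarrow V_{1}$ is \'etale in codimension one.
  \item $D$ is a rational multiple of the closed fibre. It is also the direct
    image of a Weil divisor on $V$, because $\sum_{g}gZ$ is a sum over the cosets
    of $H$.
  \end{itemize}

  We first reduce to the case of a trivial torsor. Let $d$ be the greatest common
  divisor of the multiplicities in the closed fibre of a resolution of $V_{1}$.
  The normalised base change of degree $d$ is \'etale over the resolution. As
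  $V_{1}$ is log terminal, it is also \'etale over $V_{1}$ \cite{Takayama}. The
  induced cover of $V$ is connected, since $H$ permutes its components
  transitively and has a fixed point. Passing to these covers preserves the three
  properties, so we may assume $d=1$. Then, \'etale locally on the base, the torsor
  has a zero-cycle of degree one, and hence a rational point. This point makes the
  generic fibre of $V\rightarrow C$ an abelian surface with an $H$-invariant
  origin. Let $\mathcal{A}$ be its N\'eron model.

  A small $\QQ$-factorialisation of $V$ is Gorenstein and terminal, so it is
  factorial. The zero section meets its closed fibre with intersection number
  one. Therefore the closed fibre of $V$ has a component of multiplicity one.

  Let $t$ be a local parameter on $C$ and $\eta$ a generator of the invariant
  relative $2$-forms on $\mathcal{A}$. For some integer $j$, the form
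  $t^{j}\eta\wedge dt$ generates $\omega_{V}$. Each component of the closed fibre
  of $\mathcal{A}$ has discrepancy $j$ over $V$, so $j\ge0$. By the N\'eron mapping
  property, $\eta\wedge dt$ is regular along the component of multiplicity one, so
  $j\le0$. Since $V$ is terminal, the identity component of the closed fibre of
  $\mathcal{A}$ therefore appears as a divisor $D_{0}$ on $V$.

  The divisor $D_{0}$ is $H$-invariant and has multiplicity one. Its image $D_{1}$
  has multiplicity $|H|$ in the closed fibre of $V_{1}$, and
  $D_{0}\rightarrow D_{1}$ has degree $|H|$. As $D$ is a direct image, its
  coefficient at $D_{1}$ is divisible by $|H|$. So $D$ is an integral multiple of
  the closed fibre, and it is Cartier.
\end{proof}

\begin{proposition}\label{indivisible}
  If a sheaf $E$ on a closed fibre of a chart is of type $\lambda v$, then
  $\lambda$ is an integer.
\end{proposition}

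\begin{proof}
  Suppose a prime $p$ divides the denominator of $\lambda$. Every divisor on $F$
  extends to $X$. Therefore
  \begin{equation}\label{divides}
    p\mid\chi(v\otimes L)\quad\text{for all line bundles $L$ on $F$.}
  \end{equation}
  If $F$ is a curve, line bundles generate its Grothendieck group, and this
  contradicts (\ref{one}). If $F$ is a surface, the Grothendieck group is
  generated by line bundles and closed points. A closed point of degree $d$ pairs
  with $v$ to give $rd$. So there is a closed point for which $p\nmid rd$. In
  particular, $p\nmid e$.

  \smallskip\noindent
  \underline{\textsl{The case $\chi(\cO_{F})\ne0$.}}
  Let $(r_{0},c,s_{0})$ be the Mukai vector of $\Theta(\cO_{y})$. We have
  $r=er_{0}$ and $c^{2}=2r_{0}s_{0}$. The norm of $c$ is a Galois invariant element
  of the Picard group of $F_{\overline{K}}$. By Tsen's theorem it comes from a line
  bundle on $F$, whose pull-back has class $ec$. By Riemann--Roch,
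  (\ref{divides}) gives
  $$p\mid r_{0}+s_{0}+r_{0}s_{0}(2j+r_{0}j^{2})\quad\text{for all }j\in e\ZZ.$$
  With $j=0$ we get $p\mid r_{0}+s_{0}$, hence $p\nmid r_{0}s_{0}$. With $j=\pm e$
  we get $p\mid r_{0}e^{2}\pm2e$. So $p\mid4e$, which forces $p=2$. But then
  $p\mid r_{0}e^{2}$, a contradiction.

  \smallskip\noindent
  \underline{\textsl{The case $\chi(\cO_{F})=0$.}}
  Let $E$ lie over $s\in S$ and let $Z$ be its two-dimensional cycle. The
  quadratic terms of $\chi(E(D))=\lambda\chi(v(D))$ give
  $$(\pi_{\ast}Z-\lambda rX_{s})\cdot D\cdot D'=0$$
  for all divisors $D,D'$. Zariski's lemma on a general hyperplane section of $X$
  implies $\pi_{\ast}Z=\lambda rX_{s}$. This divisor has intersection number
  $\lambda rd$ with the closure of our closed point. By lemma \ref{neron}, the
  denominator of this number is prime to $p$. As $p\nmid rd$, this is a
  contradiction.
\end{proof}

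Fix an ample line bundle $\cO(1)$ on $X$. If $\cV$ is a vector bundle on $\cX$,
we define $\cV$-(semi-)stability of pure sheaves on the fibres of a chart in the
usual way, with $k\mapsto\chi(E\otimes\cV(k))$ as the Hilbert polynomial.

\begin{proposition}\label{moduli}
  There is a vector bundle $\cV$ for which all $\cV$-semi-stable sheaves of type
  $v$ are stable. Their relative moduli spaces on the charts glue to a
  representable projective morphism $\mathcal{M}\rightarrow\cS$, which carries a
  twisted universal sheaf.
\end{proposition}

\begin{proof}
  By Riemann--Roch, $\chi(E(D))$ depends linearly on
  $\exp(D)\in H^{\ast}(X,\QQ)$. So there are finitely many divisors $D_{j}$ which
  suffice to test the type of a sheaf. We consider the bundles
  $\cV=\bigoplus_{j}\cO(D_{j})^{\oplus a_{j}}$ with positive integers $a_{j}$.

  For a fixed large $k$, all $\QQ$-divisors $c_{1}(\cO(k))\pm D_{j}$ are ample.
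  Hence the $\cV$-slope of a pure sheaf differs from its ordinary slope by an
  amount which is bounded independently of the sheaf and of $(a_{j})$. It follows
  that the sheaves $E$ of type $v$ which are semi-stable for some $(a_{j})$ form a
  bounded family (\cite{Simpson}, Thm.~1.1). By Grothendieck's lemma (\cite{HL},
  Lemma 1.7.9), so do their saturated subsheaves $E'$ which have the same reduced
  Hilbert polynomial as $E$ for some $(a_{j})$.

  For $0\ne E'\ne E$, let $\lambda\in(0,1)$ be the ratio of the multiplicities and
  put
  $$\delta_{j}=\chi(E'(D_{j}))-\lambda\chi(E(D_{j})).$$
  Only finitely many vectors $(\delta_{j})$ occur. By proposition
  \ref{indivisible}, none of them is zero. Equality of the reduced Hilbert
  polynomials implies $\sum a_{j}\delta_{j}=0$. So we only have to choose
  $(a_{j})$ outside finitely many hyperplanes.

  The functor $E\mapsto\cV\otimes E$ identifies $\cV$-semi-stable sheaves with
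  semi-stable modules over $\mathcal{E}nd(\cV)$. Their relative moduli space exists
  by \cite{Simpson}, Thm.~4.7, and it is proper by Langton's argument (\cite{HL},
  section 2.B); see also \cite{YoshiokaTwisted}. Being of type $v$ is an open and
  closed condition. The moduli space, its twisted universal sheaf and its
  relatively ample determinant line bundle commute with \'etale base change. Hence
  they descend to $\cS$.
\end{proof}

\begin{proposition}\label{embedding}
  The generic fibre of $\mathcal{M}\rightarrow S$ contains $F'$ as a closed
  substack. Over $F'$ the universal sheaf can be untwisted, and on a chart it
  induces an equivalence $D^{b}(\wt{F}')\rightarrow D^{b}(\wt{F})$.
\end{proposition}

\begin{proof}
  The generic fibre is $[M/G]$, where $M$ is the moduli space of stable sheaves
  of type $v$ on $\wt{F}$. By (\ref{one}), the determinant of the cohomology of
  the universal sheaf tensored with $\mathcal{W}$ is an equivariant twisted line
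  bundle of weight one. It untwists the universal sheaf on $[M/G]$. It remains to
  find a suitable equivariant embedding $\wt{F}'\subset M$.

  Suppose $\chi(\cO_{F})=0$. The pull-back of a simple semi-homogeneous bundle
  under a suitable isogeny is a sum of copies of one line bundle
  \cite{MukaiSemi}. Such a bundle is therefore semi-stable for any twist and any
  polarisation. So the kernel of $\Theta$ defines an equivariant morphism
  $\wt{F}'\rightarrow M$. As $\Theta$ is fully faithful, this morphism is
  injective on geometric points and tangent vectors. It is a closed embedding.

  Suppose $\chi(\cO_{F})\ne0$. Let $M_{0}\subset M$ be the open and closed
  subscheme of sheaves which have the Mukai vector of some $\Theta(\cO_{y})$. This
  vector is primitive, isotropic and of positive rank, and semi-stability implies
  stability. Hence $M_{0}$ has exactly one geometric component for each geometric
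  component of $\wt{F}$. Each of them is a K3 surface, and the universal sheaf
  induces an equivalence (\cite{MukaiK3}; for twisted stability see
  \cite{YoshiokaTwisted} and \cite{BayerMacri}, section 6). Together with $\Theta$
  we obtain an equivariant equivalence $D^{b}(\wt{F}')\rightarrow D^{b}(M_{0})$
  over $K$ which preserves the Mukai vector $u$ of a point.

  We turn it into an isomorphism by means of the Torelli theorem; compare
  \cite{LO}. Identify $\overline{K}$ with $\CC$. On $u^{\perp}/u$ the equivalence
  induces Hodge isometries between the lattices $H^{2}$ of corresponding geometric
  components. On $\ell$-adic cohomology, these isometries commute with the action
  of $\Pi=\mathrm{Gal}(\overline{K}/K)\times G$. Each of them can be corrected by a
  unique sign and a unique element of the Weyl group so that it preserves the
  ample cones. By uniqueness, the corrected isometries still commute with $\Pi$.
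  By the Torelli theorem they are induced by isomorphisms. These commute with
  $\Pi$ as well, because automorphisms of a K3 surface act faithfully on $H^{2}$.
  Galois descent gives an equivariant isomorphism $\wt{F}'\cong M_{0}$.
\end{proof}

\section{Minimal models}
\label{sec:minimal}

Two birational varieties are \emph{$K$-equivalent} if their canonical divisors
have the same pull-back to a common resolution. Kawamata proved that
$K$-equivalent projective $\QQ$-factorial terminal threefolds have derived
equivalent canonical stacks (\cite{KawamataDK}, Thm.~1.7; see also \cite{AC}).
This gives the case $\dim S=3$ of the following theorem, and we use it again in
the last step of the proof.

\begin{theorem}\label{main}
  Let $X\rightarrow S$ and $X'\rightarrow S'$ be $K$-trivial fibrations. Suppose
  that $S$ and $S'$ are birational over a projective variety $S_{0}$, and that
  $K_{X}$ and $K_{X'}$ are nef over $S_{0}$. If the generic fibres $F$ and $F'$ are
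  derived equivalent over $K=\CC(S)=\CC(S')$, then
  $$D^{b}(\cX)\cong D^{b}(\cX').$$
  Moreover, the $\QQ$-divisors on $S$ and $S'$ from which $K_{X}$ and $K_{X'}$ are
  pulled back become $\QQ$-linearly equivalent on a common resolution.
\end{theorem}

The two main cases are $S=S'=S_{0}$, where the nefness condition is automatic,
and the case of two minimal threefolds with $S_{0}$ a point.

We may assume $\dim S\le2$. Let $\cY\subset\mathcal{M}$ be the reduced closure of
$F'$, and let $Y$ be its coarse moduli space. The variety $Y$ is projective over
$S$ and birational to $X'$. Let $\Phi:D^{b}(\cY,\alpha)\rightarrow D^{b}(\cX)$ be
the functor defined by the twisted universal sheaf.

\begin{lemma}\label{twisted}
  The functor $\Phi$ is an equivalence which identifies the perfect complexes.
  The stack $\cY$ has isolated hypersurface singularities.
\end{lemma}

\begin{proof}
  The functor $\Phi$ and its left adjoint commute with \'etale base change on
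  $\cS$. So we may work with a chart $\wt{X}$ and with $\wt{Y}=\cY\times_{\cS}U$.
  By proposition \ref{embedding}, $\wt{Y}$ is a disjoint union of integral
  threefolds, one for each component of $\wt{X}$. We apply theorem \ref{criterion}
  (ii) to such a pair of components and its stabiliser in $G$. The quotient of the
  component of $\wt{X}$ is $X_{U}$, which is $\QQ$-factorial.

  Condition (A) holds because $\omega_{\wt{X}}$ is trivial, and (B) follows from
  stability. A family of sheaves on the fibres, regarded as a family on $\wt{X}$,
  determines its morphism to $U$ through the action of $\cO(U)$. Hence (C) follows
  from the universal property of the moduli space. By proposition
  \ref{embedding}, there is a dense open subset of $U$ over which the fibration is
  smooth and distinct members on the same fibre have no $\Ext$ groups on this
  fibre. The Koszul resolution of the fibre shows that they have none on $\wt{X}$
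  either. So $\Sigma\subset\Delta\cup(D\times D)$ for a nowhere dense closed subset
  $D\subset\wt{Y}$. This gives $\dim\Sigma\le4$, which is (D).
\end{proof}

\begin{lemma}\label{factorial}
  The class $\alpha$ is trivial, $Y$ is $\QQ$-factorial, and $\omega_{\cY}$ is the
  pull-back of $\mathcal{N}$.
\end{lemma}

\begin{proof}
  Let $L$ be an $\alpha$-twisted reflexive sheaf of rank one on $\cY$. On a chart
  we have $\Ext^{i}(L,L)\cong\Ext^{i}(\Phi L,\Phi L)$. For $i\gg0$ both sides are
  sums of local groups, so remark \ref{herbrand} gives
  $$\sum_{y\in\wt{Y}}\theta(L_{y},L_{y})
    =\sum_{x\in\wt{X}}\theta((\Phi L)_{x},(\Phi L)_{x}).$$
  On the left we use henselian local rings, over which the twist is trivial. The
  determinant of $\Phi L$ is $G$-invariant, hence $\QQ$-Cartier. By theorem
  \ref{known} (ii), the right hand side is zero and $L$ is invertible.

  Such a sheaf $L$ exists, because $\alpha$ is trivial on $F'$. Therefore $\alpha$
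  is trivial. It follows that all reflexive sheaves of rank one on $\cY$ are
  invertible, and so $Y$ is $\QQ$-factorial.

  On perfect complexes, $\Phi$ commutes with the Serre functors
  $-\otimes\omega[3]$. It also commutes with tensoring by $\mathcal{N}$. As
  $\mathcal{N}$ pulls back to $\omega_{\cX}$, we obtain
  $\Phi(\omega_{\cY})\cong\Phi(\cO_{\cY}\otimes\mathcal{N})$. This proves the last
  claim.
\end{proof}

At this point $\cY$ could still have stabilisers along a divisor, and $Y$ need
not be terminal. We exclude both by using the symmetry between $X$ and $X'$.

\begin{proof}[Proof of theorem \ref{main}]
  Let $D$ and $D'$ be $\QQ$-Cartier divisors on $S$ and $S'$ whose pull-backs are
  $\QQ$-linearly equivalent to $K_{X}$ and $K_{X'}$. The generic stabiliser of
  $\cY$ is trivial. So $K_{\cY}$ is the pull-back of $K_{Y}+B$, where $B\ge0$ is
  the branch divisor. By lemma \ref{factorial}, $K_{Y}+B$ is $\QQ$-linearly
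  equivalent to the pull-back of $D$.

  Choose a common resolution $S''$ of $S$ and $S'$. Then choose a common
  resolution $a:W\rightarrow Y$, $b:W\rightarrow X'$ which maps to $S''$, and put
  $$E=a^{\ast}(K_{Y}+B)-b^{\ast}K_{X'}.$$
  As $K_{X'}$ is nef over $S_{0}$, the divisor $-E$ is nef over $Y$. As $X'$ is
  terminal,
  \begin{equation}\label{push}
    a_{\ast}E=B+a_{\ast}(K_{W}-b^{\ast}K_{X'})
  \end{equation}
  is a sum of two effective divisors. The negativity lemma (\cite{KM}, Lemma 3.39)
  gives $E\ge0$. But $E$ is $\QQ$-linearly equivalent to the pull-back of $D-D'$,
  and $W\rightarrow S''$ has connected fibres. So $D-D'$ is $\QQ$-linearly
  equivalent to an effective divisor on $S''$.

  We now repeat the whole construction with $X$ and $X'$ interchanged. This shows
  the same for $D'-D$. As $S''$ is projective, $D\sim_{\QQ}D'$. Hence $E=0$, and
  (\ref{push}) gives $B=0$. Thus $Y$ is $K$-equivalent to $X'$, and so it has
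  canonical singularities.

  Since $B=0$, the map $\cY\rightarrow Y$ is an isomorphism in codimension one. By
  lemma \ref{factorial}, $\wt{Y}\rightarrow Y_{U}$ is the cyclic cover defined by a
  generator of $\cO(mK_{Y})$. So $\cY$ is the canonical stack of $Y$. By theorem
  \ref{criterion}, $\wt{Y}$ has the same singularities as $\wt{X}$, and hence is
  terminal. Along a divisor of discrepancy zero over $Y$, the generator has order
  zero and the cover is unramified. Such a divisor therefore lifts to one of
  discrepancy zero over $\wt{Y}$, and it cannot be exceptional. So $Y$ is
  terminal.

  Lemmas \ref{twisted} and \ref{factorial} and Kawamata's theorem now give
  $$D^{b}(\cX)\cong D^{b}(\cY)\cong D^{b}(\cX').$$
  This completes the proof.
\end{proof}

\begin{corollary}\label{classification}
  Let $X$ be a minimal threefold of positive Kodaira dimension. Let $F$ be the
  generic fibre of its Iitaka fibration $X\rightarrow S$, and put $K=\CC(S)$. For
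  a minimal threefold $X'$ the following conditions are equivalent:
  \begin{itemize}
  \item[(i)] $\cX$ and $\cX'$ are derived equivalent;
  \item[(ii)] the base of the Iitaka fibration of $X'$ can be identified with $S$
    in such a way that its generic fibre is derived equivalent to $F$ over $K$;
  \item[(iii)] $\CC(X')\cong K(F')$ for some smooth projective variety $F'$ which
    is derived equivalent to $F$ over $K$.
  \end{itemize}
  Every such variety $F'$ arises from some $X'$.
\end{corollary}

\begin{proof}
  Assume (i). The kernel of the equivalence commutes with the kernels of the
  Serre functors. As $\cX$ has only finitely many points with non-trivial
  stabiliser, the morphisms from the kernel of the identity to that of
  $-\otimes\omega_{\cX}^{k}$ are the sections of $\omega_{\cX}^{k}$. As in
  \cite{Toda}, section 4, we obtain an isomorphism of the canonical rings which is
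  compatible with their actions on the two categories. By abundance, it identifies
  the bases of the Iitaka fibrations. An object is annihilated by a non-zero
  pluricanonical form if and only if its support does not dominate $S$. The
  quotient of $D^{b}(\cX)$ by these objects is $D^{b}(F)$. So we get an exact
  $K$-linear equivalence between the derived categories of the generic fibres.
  This is (ii), and (ii) clearly implies (iii).

  Let $F'$ be derived equivalent to $F$ over $K$. Extend it to a smooth threefold
  which is projective over $S$, and let $X''$ be a relative minimal model. Its
  canonical class is semi-ample over $S$ and torsion on $F'$. It therefore defines
  a $K$-trivial fibration $X''\rightarrow S''$ with $S''$ birational over $S$.
  Theorem \ref{main} with $S_{0}=S$ shows that $\cX''$ is derived equivalent to
  $\cX$ and that $K_{X''}$ is nef. This proves the last claim. If (iii) holds,
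  $X'$ and $X''$ are birational minimal threefolds. They are $K$-equivalent, and
  Kawamata's theorem gives (i).
\end{proof}

Our last result starts from smooth threefolds, but the singular theory is needed
for its proof.

\begin{corollary}\label{mmp}
  Let $X_{1}$ and $X_{2}$ be derived equivalent smooth projective threefolds of
  non-negative Kodaira dimension. Then the canonical stacks of any minimal models
  of $X_{1}$ and $X_{2}$ are derived equivalent.
\end{corollary}

\begin{proof}
  By Kawamata's theorem it suffices to treat one pair of minimal models. Let
  $\Gamma\subset X_{1}\times X_{2}$ be the support of the kernel, which is also the
  support of the inverse kernel. Both projections of $\Gamma$ are surjective with
  connected fibres. Choose effective pluricanonical divisors $D_{1}$ and $D_{2}$
  which correspond under the isomorphism of canonical rings. By \cite{Toda},
  section 5,
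  \begin{equation}\label{saturated}
    \Gamma\cap(D_{1}\times X_{2})=\Gamma\cap(X_{1}\times D_{2}).
  \end{equation}
  If $D_{1}=0$, then $D_{2}=0$ and both threefolds are already minimal. So assume
  $D_{1}\ne0$.

  Call two points of $X_{1}$ equivalent if they are joined by a chain of fibres
  $\Gamma_{y}$ with $y\in X_{2}$. By the quotient theorem of Campana
  (\cite{Campana}; \cite{Kollar}, Thm.~IV.4.16), there are a dense open subset
  $U_{1}\subset X_{1}$ and a proper morphism $U_{1}\rightarrow T$ whose fibres are
  equivalence classes. By (\ref{saturated}), the support of $D_{1}$ is a union of
  classes. Hence $\dim T>0$. After shrinking $T$, we may assume that $T$ is smooth
  and affine and that $U_{1}$ is disjoint from $D_{1}$.

  Let $U_{2}$ be the open set of those $y$ with $\Gamma_{y}\subset U_{1}$. It is
  disjoint from $D_{2}$, and $U_{1}$ and $U_{2}$ have the same preimage in
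  $\Gamma$. So the kernel restricts to an equivalence between $D^{b}(U_{1})$ and
  $D^{b}(U_{2})$. The endomorphism ring of the restricted kernel is identified
  with both $\cO(U_{1})=\cO(T)$ and $\cO(U_{2})$. This defines a morphism
  $U_{2}\rightarrow T$ for which the equivalence is linear over $\cO(T)$. The
  morphism is proper, because the part of $\Gamma$ over $U_{1}$ is proper over $T$
  and surjects onto $U_{2}$. By localisation, the generic fibres $F_{1}$ and
  $F_{2}$ are derived equivalent over $\CC(T)$.

  It remains to find a minimal model of $X_{i}$ with a $K$-trivial fibration whose
  generic fibre is $F_{i}$. The minimal model programme does not change the
  complement of $D_{i}$. It gives a minimal model $X$ which contains $U_{i}$. Let
  $M$ be a general member of the movable linear system on $X$ which is induced by
  a projective embedding of $T$. We run the minimal model programme for
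  $K_{X}+\varepsilon M$. For small rational $\varepsilon>0$, all its steps are
  flops, by the bound on the length of extremal rays as in \cite{KawamataFlops}.
  They take place in the base locus of the system, which is disjoint from $U_{i}$.
  So we may assume that $K_{X}$ and $K_{X}+\varepsilon M$ are both nef.

  By log abundance both divisors are semi-ample. Their sum defines a fibration
  $X\rightarrow S$, and $K_{X}$ is $\QQ$-linearly equivalent to a pull-back from
  $S$. This fibration contracts the fibres of $U_{i}\rightarrow T$, because $K_{X}$
  and $M$ are torsion on them. It separates general ones, because $M$ does. Hence
  $\CC(S)=\CC(T)$, and the generic fibre is $F_{i}$. Theorem \ref{main}, with
  $S_{0}$ a point, completes the proof.
\end{proof}

\end{document}
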